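\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}

\title{Unique continuation for stochastic heat equations\\ with white or spatially rough noise}
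\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that two solutions of a stochastic heat equation with Lipschitz coefficients and space-time white noise, started from different initial conditions, almost surely never coalesce. Moreover, their difference vanishes to finite order at every point of space-time. The initial conditions need not be ordered and the equation may be a system. The results extend to coloured noise in any dimension and to noise rougher than white in dimension one. The proofs use the Hilbert--Schmidt estimate behind the analytically weak theory of \cite{Ger} to obtain Carleman estimates that hold pathwise.
\end{abstract}

\section{Introduction}

Let $X$ be the torus $\T^d=(\R/2\pi\Z)^d$ or $\R^d$, let $\xi$ be a vector of finitely many independent space-time white noises, and set $D=(1-\Delta)^{1/2}$. We study $\R^m$-valued solutions of
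\begin{equation}\label{eq:SHE}
\partial_t u=\Delta u+\Div a(u)+b(u)+\sigma(u)D^\gamma\xi,
\end{equation}
understood in the It\^o sense. Throughout the article we assume
\begin{equation}\label{eq:range}
\gamma<\tfrac14\quad\text{if }d=1,\qquad\qquad \gamma<1-\tfrac d2\quad\text{if }d\geq2.
\end{equation}
These are the ranges in which the nonlinear stochastic heat equation is known to be well posed, see \cite{Walsh,Dalang,HHLNT,Ger}. The case to keep in mind is space-time white noise: $d=1$, $\gamma=0$.

Our question is whether the equation can forget its initial condition. Can two solutions, driven by the same noise but started differently, become equal at a later time, either everywhere or on some open set? For deterministic parabolic equations they cannot. This is the content of the classical theorems on backward uniqueness \cite{LM,AN} and strong unique continuation \cite{Poon,Esc,EFV,KT}.

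For stochastic equations, the available answers are of two kinds. The first kind relies on order. For a scalar equation with \emph{ordered} initial conditions, the solutions become strictly ordered at once. This goes back to Mueller \cite{Mueller}, see also \cite{Shiga,CH}. For the scalar linear equation one also has total positivity \cite{AJRS}. The second kind adapts the deterministic methods: logarithmic convexity \cite{BN,LY}, transformation to a random PDE \cite{BR}, or Carleman estimates in mean square \cite{Zhang}. These works need the noise to be regular in space. With white noise the solution is not in $H^1$ and the It\^o correction of its $L^2$ norm is infinite, so their starting point is lost. To our knowledge, for white noise even backward uniqueness has remained open, both for systems and for nonlinear scalar equations with unordered data.

The purpose of this article is to prove both backward uniqueness and strong unique continuation for \eqref{eq:SHE}, in the whole range \eqref{eq:range}.

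\begin{remark}
A mean square estimate shows that the solutions cannot agree at time $T$ \emph{with probability one}. If $a=b=0$, this much follows by taking expectations in the equation. We prove that they agree with probability zero, and we do so for all times and places simultaneously.
\end{remark}

\subsection{Nonlinear equations}

Write $\scal{\eta}=(1+|\eta|^2)^{1/2}$ and $\|f\|_{H^s}=\|D^sf\|_{L^2}$, and set
\[
\beta=\max(\gamma,0).
\]
Let $(e^n)_n$ be the real trigonometric basis of $L^2(\T^d)$ or the Hermite basis of $L^2(\R^d)$. On a filtered probability space satisfying the usual conditions, we represent $\xi$ as $\sum_ne^n\dot W^n$, where the $W^n$ are independent vector-valued Brownian motions. Noise coefficients are therefore matrix-valued. We use Euclidean norms for vectors and matrices and suppress components from the notation. By Parseval's identity,
\begin{equation}\label{eq:parseval}
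\sum_n|(gD^\gamma e^n,\varphi)|^2=\|g\varphi\|_{H^\gamma}^2
\end{equation}
for every scalar test function $\varphi$, where $(\cdot,\cdot)$ is the $L^2$ pairing.

\begin{definition}\label{def:weak}
Let $O\subset X$ be open and let $w,F,g$ be progressively measurable. We say that
\begin{equation}\label{eq:linear}
dw=(\Delta w+F)\,dt+\sum_ngD^\gamma e^n\,dW^n
\end{equation}
holds on $O$ if for every $\varphi\in C_c^\infty(O)$, almost surely for all $t\geq0$, the integrals below are well defined and
\[
(w_t,\varphi)=(w_0,\varphi)+\int_0^t\big((w_s,\Delta\varphi)+(F_s,\varphi)\big)\,ds+\sum_n\int_0^t(g_sD^\gamma e^n,\varphi)\,dW^n_s.
\]
A solution of \eqref{eq:SHE} is an adapted continuous random field $u$ on $[0,\infty)\times X$ for which this holds with $O=X$, $w=u$, $F=\Div a(u)+b(u)$ and $g=\sigma(u)$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $u$ and $\bar u$ be solutions of \eqref{eq:SHE} driven by the same noise. Assume one of the following.
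\begin{enumerate}[(i)]
\item $X=\T^d$, $\gamma\leq0$, and $a,b,\sigma$ are locally Lipschitz.
\item $X=\R^d$, $\gamma\leq0$, and $a,b,\sigma$ are Lipschitz. For some $c_0>0$, the field $e^{-c_0|x|}(|u|+|\bar u|)$ is almost surely bounded on $[0,T]\times\R^d$ for every $T$.
\item $X=\T$, $\gamma\in(0,\frac14)$, $b$ is locally Lipschitz, $a,\sigma\in C^{1+\vartheta}_{\mathrm{loc}}$, and almost surely $u,\bar u\in L^\infty_{\mathrm{loc}}([0,\infty);C^\nu)$. Here $\vartheta,\nu\in(0,1)$ and $\vartheta\nu>\gamma$.
\end{enumerate}
Then almost surely on the event $\{u_0\neq\bar u_0\}$:
\begin{enumerate}[(a)]
\item $u_t\neq\bar u_t$ for all $t\geq0$;
\item for every compact $\mathcal C\subset(0,\infty)\times X$ there are random $c>0$ and $N<\infty$ such that
\[
\int_{B(x,\rho)}|u_t-\bar u_t|^2\geq c\rho^N\qquad\text{for all }(t,x)\in\mathcal C,\ \rho\in(0,1].
\]
\end{enumerate}
\end{theorem}

Let us comment on the scope of the theorem.
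\begin{enumerate}[(1)]
\item \emph{Supports}. If $b(0)=0$ and $\sigma(0)=0$, one may take $\bar u=0$. A solution with nonzero initial condition then has full support at all positive times. This extends the support theorem of \cite{Mueller} to signed and to vector-valued solutions.

\item \emph{Coefficients}. No nondegeneracy of $\sigma$ is needed, and case (i) includes the stochastic Burgers equation with multiplicative white noise. The assumptions in (iii) are met by the solutions constructed in \cite[Sec.~1.2]{Ger}.

\item \emph{Sharpness}. Lipschitz continuity cannot be replaced by H\"older continuity. For white noise and $\sigma(u)=|u|^p$ with $\frac12\leq p<1$, there are nonzero solutions with compact support \cite{MP,Perkins}, so (b) fails. For $p=\frac12$ they die out in finite time \cite{Perkins}, so (a) fails too.

\item \emph{Limitations}. The exceptional null set depends on the pair $(u,\bar u)$. We do not prove that a stochastic flow, when it exists, is injective on all initial conditions at once.
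\end{enumerate}

\subsection{Backward uniqueness}

Part (a) follows from a statement about linear differential inequalities.

\begin{theorem}\label{thm:BU}
Let $w$ be an adapted continuous $H^{\beta-1}$-valued process whose paths belong to $L^2_{\mathrm{loc}}([0,\infty);H^\beta)$, and let \eqref{eq:linear} hold on $X$. Suppose that almost surely, on each bounded time interval, there is a finite $L$ such that
\begin{equation}\label{eq:ineq}
\|F_t\|_{H^{\beta-1}}+\|g_t\|_{H^\beta}\leq L\|w_t\|_{H^\beta}\qquad\text{for a.e.\ }t.
\end{equation}
Then almost surely on $\{w_0\neq0\}$ one has $w_t\neq0$ for all $t\geq0$.
\end{theorem}

We explain the proof for $X=\T$ and $\gamma\geq0$. The key step of \cite{Ger}, which builds on \cite[Lem.~8.4]{Krylov} and \cite{DGG}, is to measure the noise term in a weak norm and to exchange the noise index with the Fourier index. For any weights $\mathsf a_k\geq0$, this gives
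\begin{equation}\label{eq:swap}
\sum_n\sum_k\mathsf a_k|(gD^\gamma e^n,e^k)|^2=\sum_k\mathsf a_k\|ge^k\|_{H^\gamma}^2\lesssim\|g\|_{H^\gamma}^2\sum_k\mathsf a_k\scal{k}^{2\gamma}.
\end{equation}
In \cite{Ger} the weights are those of a negative Sobolev norm. We centre them at a large eigenvalue $\lambda$ instead:
\[
\mathsf a_k=\frac{\scal{k}^{2\gamma}}{|k^2-\lambda|+\sqrt\lambda}.
\]
Such weights arise when one inverts the heat operator conjugated by a Carleman weight. The last sum in \eqref{eq:swap} is then finite precisely when $\gamma<\frac14$, and in that case it is $O(\lambda^{2\gamma-1/2}\log\lambda)$. So the noise is a small perturbation.

The inverse operator is not causal, since it solves for low frequencies backward in time. It is deterministic, however, so applying it to the noise term still gives an It\^o integral. We compare this integral pathwise with its own quadratic variation. The price is a union bound over the dyadic values which the quadratic variation can take. There are $O(\lambda)$ such values, while each comparison fails with probability at most $\exp(-\lambda^{c})$.

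\subsection{Strong unique continuation}

Part (b) follows from (a) and a local statement, in which no boundary condition is imposed.

\begin{theorem}\label{thm:SUC}
Let $O\subset X$ be open and connected and let $w$ be an adapted continuous random field on $[0,\infty)\times O$. Let \eqref{eq:linear} hold on $O$ with $F=f^0+\Div f^1$. Suppose that almost surely, on each compact subset of $[0,\infty)\times O$, there is a finite $L$ such that
\begin{equation}\label{eq:pointwise}
|f^0|+|f^1|+|g|\leq L|w|.
\end{equation}
If $\gamma>0$, suppose in addition that $g=\Sigma w$ and that, for some $\nu\in(\gamma,1)$, the spatial $C^\nu$ norms of $\Sigma$ and $w$ are almost surely locally bounded.

Then almost surely the following holds. For every $t_1>0$ with $w_{t_1}\not\equiv0$ and every $x_1\in O$, there are $N<\infty$, $\rho_0>0$ and a neighbourhood of $(t_1,x_1)$ such that, for all $(t,x)$ in this neighbourhood,
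\begin{equation}\label{eq:finite}
\int_{B(x,\rho)}|w_t|^2\geq\rho^N\qquad\text{for all }\rho\leq\rho_0.
\end{equation}
\end{theorem}

Here the Fourier basis in \eqref{eq:swap} is replaced by the Hermite basis. Several deterministic ingredients are borrowed. Self-similar variables, with exponents in the spectral gaps of the Hermite operator, come from \cite{Poon,Esc,KT}. Placing the pole of the Gaussian weight slightly after the time of interest is taken from \cite{EFV}. Iterating an inequality between three scales is a standard device, see e.g.\ \cite{Simon}.

\section{Proofs}

We first fix some exponents. If $d=1$, let $\alpha=1+2\beta$. If $d\geq2$, choose $\alpha\in(1,2)$ with $2\gamma\leq\alpha-d$. By \eqref{eq:range},
\[
\theta:=\alpha+2\beta-1\in[0,1),\qquad\delta:=\tfrac18(1-\theta)>0.
\]
The constants in $\lesssim$ depend only on the dimensions and on these exponents. The Fourier transform is unitary, and on the torus integrals over frequencies stand for sums. We write $\|\cdot\|$ for the spatial $L^2$ norm. We use the following standard fact, which is immediate from the Slobodeckij form of the norm: on $\T$ and on $\R$, multiplication by a function in $C^\nu$ is bounded on $H^\beta$ if $\nu>\beta$.

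The next lemma is our only probabilistic tool. It combines the exponential inequality of \cite{KS,Pinelis} with the peeling argument familiar from self-normalised processes \cite{PLS}. For a martingale $M$ in a Hilbert space, $\scal{M}$ denotes the trace of its quadratic variation.

\begin{lemma}\label{lem:mart}
Let $M$ be a continuous local martingale in a separable Hilbert space, started at $0$. Then for $\kappa>0$ and $0<y_0\leq y_1$,
\[
\bP\Big(\exists t:\ \scal{M}_t\leq y_1,\ \|M_t\|^2\geq\kappa\big(y_0+\scal{M}_t\big)\Big)\leq2\Big(2+\log_2\frac{y_1}{y_0}\Big)e^{-\kappa/4}.
\]
\end{lemma}

\begin{proof}
For $q>0$, the Hessian of $z\mapsto\cosh(q\|z\|)$ is at most $q^2\cosh(q\|z\|)$ times the identity. By It\^o's formula, $\cosh(q\|M\|)\exp(-q^2\scal{M}/2)$ is a nonnegative supermartingale. The maximal inequality with $q=x/y$ gives
\[
\bP\big(\exists t:\ \|M_t\|\geq x,\ \scal{M}_t\leq y\big)\leq2e^{-x^2/(2y)}.
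\]
Let $t$ be as in the statement, and let $i\geq0$ be the least integer with $\scal{M}_t\leq2^iy_0$. Then $i\leq1+\log_2(y_1/y_0)$ and $\|M_t\|^2\geq\kappa2^{i-1}y_0$. Apply the last display with $y=2^iy_0$ and $x^2=\kappa y/2$, and sum over $i$.
\end{proof}

Below, all exceptional events come from countably many applications of this lemma with deterministic $\kappa,y_0,y_1$. The assumptions involving $L$ are used pathwise, so no localisation is needed.

\subsection{Backward uniqueness}

For $j\in\N_0$, let $\Pi_j$ be the Fourier projection onto the shell $A_j=\{j\leq|\eta|<j+1\}$. We need the following version of \eqref{eq:swap}.

\begin{lemma}\label{lem:shell}
For all $g\in H^\beta$ and $j\in\N_0$,
\[
\sum_n\|\Pi_j(gD^\gamma e^n)\|_{H^\beta}^2\lesssim(1+j)^\theta\|g\|_{H^\beta}^2.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:parseval} with $\varphi=e^{-i\eta\cdot x}$, the left-hand side equals
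\[
(2\pi)^{-d}\int|\hat g(\zeta)|^2\int_{A_j}\scal{\eta}^{2\beta}\scal{\eta-\zeta}^{2\gamma}\,d\eta\,d\zeta.
\]
If $d=1$, then $A_j$ has measure at most $2$ and $\scal{\eta-\zeta}^{2\gamma}\lesssim\scal{\eta}^{2\beta}\scal{\zeta}^{2\beta}$. The inner integral is therefore $\lesssim(1+j)^{4\beta}\scal{\zeta}^{2\beta}$, and $4\beta=\theta$.

If $d\geq2$, then $\beta=0$. For $R\geq1$, the set $A_j\cap B(\zeta,R)$ has Lebesgue measure, and number of lattice points, $\lesssim\min(R,1+j)^{d-1}$. Since $1<\alpha<d$, the inner integral is
\[
\lesssim\sum_{R\in\{1,2,4,\ldots\}}R^{\alpha-d}\min(R,1+j)^{d-1}\lesssim(1+j)^{\alpha-1}=(1+j)^\theta.\qedhere
\]
\end{proof}

Summing over $j$ gives $\sum_n\|gD^\gamma e^n\|_{H^{\beta-1}}^2\lesssim\|g\|_{H^\beta}^2$. In the setting of Theorem \ref{thm:BU}, the equation \eqref{eq:linear} therefore holds as an identity in $H^{\beta-2}$.

\begin{proof}[Proof of Theorem \ref{thm:BU}]
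Let $\varsigma$ be the first time at which $w$ vanishes. Multiplying $w,F,g$ by $\bone_{[0,\varsigma]}$ preserves the assumptions, so we may suppose that $w_t=0$ for $t\geq\varsigma$.

For each $L\in\N$ we will find $T=T(L)\in(0,1]$ for which the following implication holds almost surely: if \eqref{eq:ineq} holds on $[0,T]$ and
\begin{equation}\label{eq:event}
\|w_0\|_{H^{\beta-1}}+\|w\|_{L^2([0,T];H^\beta)}\leq L,\qquad w_T=0,
\end{equation}
then $w_0=0$. Applying this to $w_{t_*+\cdot}$ for all $L$ and all $t_*\in T(L)\N_0$ rules out $0<\varsigma<\infty$, which proves the theorem.

\emph{Step 1: a representation formula.} Set $\Lambda=\sum_jj\Pi_j$. The symbol of $\Delta+\Lambda^2$ is bounded in absolute value by $2|\eta|$. We may thus write the drift of $w$ as $-\Lambda^2w+\tilde F$, where \eqref{eq:ineq} implies $\|\tilde F\|_{H^{\beta-1}}\leq(L+2)\|w\|_{H^\beta}$.

For an integer $\lambda\geq2$, put
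\[
\phi(t)=\lambda\Big(t+\frac{t^2}{2T}\Big),\qquad\phi_j(t)=\phi(t)-j^2t,\qquad v_t=e^{\phi(t)}w_t.
\]
On $[0,T]$ we have $\phi'\in[\lambda,2\lambda]$ and $\phi''=\lambda/T$. Let $t_j$ be the minimiser of $\phi_j$ on $[0,T]$, and define
\[
G_j(t,s)=e^{\phi_j(t)-\phi_j(s)}\big(\bone_{s\leq t<t_j}-\bone_{t_j<t\leq s}\big),\qquad G(t,s)=\sum_jG_j(t,s)\Pi_j.
\]
Let $\cH=L^2([0,T];H^\beta)$ and consider the $\cH$-valued local martingale
\[
M_r=\sum_n\int_0^re^{\phi(s)}G(\cdot,s)(g_sD^\gamma e^n)\,dW^n_s,\qquad r\in[0,T].
\]
It is well defined by the computation leading to \eqref{eq:qv} below.

The process $e^{j^2t}\Pi_jw_t$ has differential $e^{j^2t}\Pi_j(\tilde F\,dt+\sum_ngD^\gamma e^n\,dW^n)$. Integrate this over $[0,t]$ if $t<t_j$ and over $[t,T]$ if $t>t_j$. Using the stochastic Fubini theorem, we obtain almost surely on $\{w_T=0\}$
\begin{equation}\label{eq:rep}
v=G(\cdot,0)w_0+\int_0^Te^{\phi(s)}G(\cdot,s)\tilde F_s\,ds+M_T.
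\end{equation}

\emph{Step 2: bounds on the three terms.} If $G_j(t,s)\neq0$, then the affine function $\phi_j'$ does not change sign between $s$ and $t$, and
\[
\phi_j(t)-\phi_j(s)=-\tfrac12\big(|\phi_j'(t)|+|\phi_j'(s)|\big)|t-s|.
\]
Consequently
\begin{equation}\label{eq:G}
|G_j(t,s)|\leq\exp\Big(-\tfrac12|t-s|\max\big(|\phi'(s)-j^2|,\lambda|t-s|/T\big)\Big),
\end{equation}
and in particular
\begin{equation}\label{eq:G2}
\int_0^T|G_j(t,s)|^2\,dt\lesssim\frac1{|\phi'(s)-j^2|+\sqrt\lambda}.
\end{equation}
For $s=0$ the right-hand side is $\lesssim\lambda(1+j)^{-2}$. Hence the first term of \eqref{eq:rep} has $\cH$ norm $\lesssim\sqrt\lambda\|w_0\|_{H^{\beta-1}}$.

By \eqref{eq:G} and Young's inequality, the operator with kernel $G_j$ has norm $\lesssim\sqrt{T/\lambda}$ on $L^2([0,T])$. If $j^2\geq4\lambda$, its norm is also $\lesssim j^{-2}$. In either case, $1+j$ times this norm is $\lesssim\sqrt T+\lambda^{-1/2}$. Under \eqref{eq:ineq}, the second term of \eqref{eq:rep} therefore has $\cH$ norm $\lesssim L(\sqrt T+\lambda^{-1/2})\|v\|_\cH$.

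For the third term, note that for $\mu\in[\lambda,2\lambda]$,
\[
\sum_{j\geq0}\frac{(1+j)^\theta}{|\mu-j^2|+\sqrt\lambda}\lesssim\sum_{j\geq0}\frac{(j+\sqrt\mu)^{\theta-1}}{1+|j-\sqrt\mu|}\lesssim\lambda^{\frac{\theta-1}2}\log\lambda\lesssim\lambda^{-2\delta}.
\]
Together with \eqref{eq:G2} and Lemma \ref{lem:shell}, this gives
\begin{equation}\label{eq:qv}
\scal{M}_T\lesssim\lambda^{-2\delta}\int_0^Te^{2\phi(s)}\|g_s\|_{H^\beta}^2\,ds.
\end{equation}

\emph{Step 3: conclusion.} Apply Lemma \ref{lem:mart} with $\kappa=\lambda^\delta$, $y_0=1$ and $y_1=e^{4\lambda}$. The exceptional probabilities are $\lesssim\lambda\exp(-\lambda^\delta/4)$, so almost surely only finitely many of the exceptional events occur.

Assume now \eqref{eq:ineq} and \eqref{eq:event}. By \eqref{eq:qv},
\[
\scal{M}_T\lesssim L^2\lambda^{-2\delta}\|v\|_\cH^2\leq L^4e^{3\lambda}.
\]
For all large $\lambda$ we thus have $\scal{M}_T\leq y_1$, and so $\|M_T\|_\cH^2\lesssim\lambda^\delta+L^2\lambda^{-\delta}\|v\|_\cH^2$. Inserting the three bounds in \eqref{eq:rep},
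\[
\|v\|_\cH\lesssim L\sqrt\lambda+L\big(\sqrt T+\lambda^{-\delta/2}\big)\|v\|_\cH.
\]
Choose $T=T(L)$ so small that the last term can be absorbed for large $\lambda$. Then $\|v\|_\cH\lesssim L\sqrt\lambda$. Since $\phi(t)\geq\lambda t$, letting $\lambda\to\infty$ shows that $w_t=0$ for almost every $t\in(0,T)$. By continuity, $w_0=0$.
\end{proof}

\subsection{An estimate in the Hermite basis}

Let $\cN=\frac12(-\Delta+|y|^2-d)$ on $L^2(\R^d)$. Let $(h_k)_{k\in\N_0^d}$ be the normalised Hermite functions, so that $\cN h_k=|k|h_k$ with $|k|=k_1+\dots+k_d$. We collect the facts that we need.

\begin{proposition}\label{prop:hermite}
\begin{enumerate}[(i)]
\item For $s\in[0,1]$, one has $\|\varphi\|_{H^s}\lesssim\|(1+\cN)^{s/2}\varphi\|$ and $\|(1+\cN)^{-s/2}\varphi\|\lesssim\|\varphi\|_{H^{-s}}$.
\item For vector fields $f$, one has $\|(\cN+d)^{-1/2}(\nabla+y)\cdot f\|\leq\sqrt2\|f\|$.
\item For $t\notin\pi\Z$, one has $e^{-it\cN}=c_tE_te^{\frac i2(\sin t)\Delta}E_t$. Here $|c_t|=1$ and $E_t$ is multiplication by $\exp(-\frac i2|y|^2\tan\frac t2)$.
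\item If $d=1$, then $\|h_k\|_{L^\infty}\lesssim(1+k)^{-1/12}$ and $\|h_k'\|_{L^\infty}\lesssim(1+k)^{1/4}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from the form inequality $1-\Delta\lesssim1+\cN$ by interpolation and duality. Part (ii) is dual to $\|(y-\nabla)\varphi\|^2=2((\cN+d)\varphi,\varphi)$. Part (iii) is Mehler's formula \cite{Thangavelu}, and the first bound in (iv) is classical \cite[Sec.~8.91]{Szego}.

For the second bound in (iv), use $h_k''=(y^2-2k-1)h_k$. The function $Q=(h_k')^2+(2k+1-y^2)h_k^2$ has derivative $-2yh_k^2$, so it is largest at $0$. At a maximum of $|h_k'|$ one has $h_k''=0$, hence $(h_k')^2=Q\leq Q(0)$. Finally $Q(0)\lesssim(1+k)^{1/2}$, because $h_{2l}(0)^2=\pi^{-1/2}4^{-l}\binom{2l}l$ and $h_k'(0)=\sqrt{2k}\,h_{k-1}(0)$.
\end{proof}

Set $\mathsf m(\eta)=\scal{\eta}^{2\beta}$ if $d=1$ and $\mathsf m(\eta)=|\eta|^{\alpha-d}$ if $d\geq2$. In both cases
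\begin{equation}\label{eq:scaling}
\scal{\eta/\rho}^{2\gamma}\leq\rho^{d-\alpha}\mathsf m(\eta)\qquad\text{for }\rho\in(0,1].
\end{equation}
The following is the Hermite counterpart of \eqref{eq:swap}.

\begin{lemma}\label{lem:hermite}
For all $\tau\in\N_0+\frac12$ and $g\in H^\beta(\R^d)$,
\[
\sum_k\frac{(1+|k|/\tau)^\beta}{\big||k|-\tau\big|}\int\mathsf m(\eta)|\widehat{gh_k}(\eta)|^2\,d\eta\lesssim\log(2+\tau)\|g\|_{H^\beta}^2.
\]
\end{lemma}

\begin{proof}
Write $g_\eta(y)=g(y)e^{-i\eta\cdot y}$, so that $\widehat{gh_k}(\eta)=(2\pi)^{-d/2}(g_\eta,h_k)$.

\emph{The case $d=1$.} The integral equals $\|gh_k\|_{H^\beta}^2$. We claim that it is $\lesssim\|g\|_{H^\beta}^2$, uniformly in $k$. For $\beta=0$ this follows from Proposition \ref{prop:hermite} (iv). For $\beta>0$, the Slobodeckij form of the norm gives
\begin{align*}
\|gh_k\|_{H^\beta}^2&\lesssim\|h_k\|_{L^\infty}^2\|g\|_{H^\beta}^2+\|g\|^2\sup_y\int\frac{|h_k(y+z)-h_k(y)|^2}{|z|^{1+2\beta}}\,dz\\
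&\lesssim\big(\|h_k\|_{L^\infty}^2+\|h_k\|_{L^\infty}^{2-2\beta}\|h_k'\|_{L^\infty}^{2\beta}\big)\|g\|_{H^\beta}^2.
\end{align*}
The bracket is $\lesssim(1+k)^{(4\beta-1)/6}\leq1$, which proves the claim. The terms with $k\leq2\tau$ therefore contribute $\lesssim\log(2+\tau)\|g\|_{H^\beta}^2$.

For $k>2\tau$ the coefficient is $\lesssim(1+k)^{\beta-1}$. By Proposition \ref{prop:hermite} (i), these terms contribute at most a constant times
\begin{align*}
\int\scal{\eta}^{2\beta}\|(1+\cN)^{\frac{\beta-1}2}g_\eta\|^2\,d\eta&\lesssim\iint\scal{\eta}^{2\beta}\scal{\zeta}^{2\beta-2}|\hat g(\zeta+\eta)|^2\,d\zeta\,d\eta\\
&\lesssim\|g\|_{H^\beta}^2\int\scal{\zeta}^{4\beta-2}\,d\zeta.
\end{align*}
The last integral is finite because $\beta<\frac14$.

\emph{The case $d\geq2$.} Now $\beta=0$. For $|x|\geq\frac12$,
\[
|x|^{-1}\lesssim(1+x^2)^{-1/2}=\frac1\pi\int_\R K_0(|t|)e^{-itx}\,dt.
\]
The modified Bessel function $K_0$ is positive, has a logarithmic singularity at $0$, and decays exponentially. For $q>0$ and $\zeta\in\R^d$, evaluating the Gaussian integral shows that
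\[
\Big|\int e^{-q|\eta|^2}e^{-\frac i2(\sin t)|\zeta-\eta|^2}\,d\eta\Big|\lesssim(q+|\sin t|)^{-d/2}.
\]
The operator $E_t$ is unitary and commutes with multiplication by $e^{-i\eta\cdot y}$. So Proposition \ref{prop:hermite} (iii) and Plancherel's identity yield
\[
\Big|\int e^{-q|\eta|^2}\scal{e^{-it\cN}g_\eta,g_\eta}_{L^2}\,d\eta\Big|\lesssim(q+|\sin t|)^{-d/2}\|g\|^2.
\]
It follows that
\[
\int e^{-q|\eta|^2}\sum_k\frac{|(g_\eta,h_k)|^2}{\big||k|-\tau\big|}\,d\eta\lesssim\|g\|^2\int_\R K_0(|t|)(q+|\sin t|)^{-d/2}\,dt.
\]
Integrate both sides against $q^{(d-\alpha)/2-1}\,dq$ over $(0,\infty)$. On the left this produces a multiple of $|\eta|^{\alpha-d}$. On the right it produces a multiple of $\int K_0(|t|)|\sin t|^{-\alpha/2}\,dt$, which is finite because $\alpha<2$.
\end{proof}

\subsection{Strong unique continuation}

We work in the setting of Theorem \ref{thm:SUC}. Fix $L\in\N$ and a ball $B(x_*,3\varrho)$ with $\varrho<1$ whose closure lies in $O$. On the torus, we identify it with a ball in $\R^d$. We say that \emph{the $L$-bounds hold} if, on $[0,L]\times B(x_*,3\varrho)$, one has \eqref{eq:pointwise} and $|w|\leq L$, and, in the case $\gamma>0$, the spatial $C^\nu$ norms of $\Sigma$ and $w$ are at most $L$. The letter $K$ denotes constants that may depend on $L$, $\varrho$ and $\nu$.

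Let $\psi$ be a smooth cutoff with values in $[0,1]$, supported in $B(x_*,3\varrho)$ and equal to $1$ on $B(x_*,2\varrho)$. Then $\tilde w=\psi w$, extended by zero to $\R^d$, satisfies \eqref{eq:linear} with coefficients
\begin{equation}\label{eq:cutoff}
\tilde g=\psi g,\qquad\tilde f^0=\psi f^0-f^1\cdot\nabla\psi+w\Delta\psi,\qquad\tilde f^1=\psi f^1-2w\nabla\psi.
\end{equation}
Let $\cA=\{2\varrho\leq|x-x_*|\leq3\varrho\}$. Under the $L$-bounds,
\begin{equation}\label{eq:cutoff2}
|\tilde g|\leq L|\tilde w|,\qquad|\tilde f^0|+|\tilde f^1|\leq L|\tilde w|+K\bone_\cA.
\end{equation}

For a centre $z=(t_0,x_0)$ in $\cZ=[L^{-1},L]\times\bar B(x_*,\varrho)$, introduce the self-similar variables
\[
t=t(s)=t_0-e^{-2s},\qquad U_s\varphi(y)=e^{-|y|^2/2}\varphi(x_0+2e^{-s}y),\qquad V_s=U_s\tilde w_{t(s)}.
\]
Thus
\begin{equation}\label{eq:norm}
e^{2\tau s}\|V_s\|^2=2^{-d}(t_0-t)^{-\tau-d/2}\int|\tilde w_t(x)|^2\exp\Big(-\frac{|x-x_0|^2}{4(t_0-t)}\Big)\,dx.
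\end{equation}
By the chain rule, applied in the weak formulation,
\begin{equation}\label{eq:selfsim}
dV=\big(-\cN V+2e^{-2s}U_s\tilde f^0+e^{-s}(\nabla+y)\cdot U_s\tilde f^1\big)\,ds+\sum_nU_s(\tilde gD^\gamma e^n)\,dW^n_{t(s)}
\end{equation}
when tested against any $h_k$. Here the coefficients are evaluated at time $t(s)$.

Set $\ell=2^{10}$ and $c_1=\varrho^2e^{-2\ell}/32$. For $j\in\N$ and $\tau\in\N_0+\frac12$, define
\[
I_j=[j\ell,(j+1)\ell],\qquad\Psi_j=\Big(\int_{I_j}e^{2\tau s}\|V_s\|^2\,ds\Big)^{1/2},\qquad\cE_j=\exp\big(\tau j\ell-c_1e^{2j\ell}\big).
\]
The core of the proof is the following inequality between three consecutive scales.

\begin{proposition}\label{prop:three}
There is a deterministic $c_2\in(0,c_1]$ with the following property. Almost surely, if the $L$-bounds hold, then there is $j_1<\infty$ such that
\begin{equation}\label{eq:three}
\Psi_j\leq\tfrac14\Psi_{j-1}+16e^{\tau S}\|V_S\|+6\cE_j
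\end{equation}
for all $j\geq j_1$, all $z\in\cZ$, all $\tau\in\N_0+\frac12$ with $\tau\leq c_2e^{2j\ell}$, and all $S\in I_{j+1}$.
\end{proposition}

\begin{proof}
Write $r=e^{-j\ell}$ and $J=[(j-1)\ell,(j+2)\ell+1]$. We always take $j$ large, so that $t(s)\in[0,L]$ and $2e^{-s}\leq1$ on $J$. We require $3\ell c_2\leq c_1$, which ensures
\begin{equation}\label{eq:weight}
e^{\tau s}\leq e^{\tau j\ell+c_1r^{-2}}\qquad\text{on }J.
\end{equation}
In the first three steps, $z$ and $\tau$ are fixed and deterministic.

\emph{Step 1: a representation formula.} Let $J'=[(j-1)\ell+1,j\ell-1]$. Let $\chi$ be the continuous function which is $0$ to the left of $J'$, affine on $J'$, and $1$ to the right of $J'$. Then $|\chi'|\leq2/\ell$. Put $v_s=\chi(s)e^{\tau s}V_s$ and
\[
R_s=\chi'(s)e^{\tau s}V_s+\chi(s)e^{\tau s}\big(2e^{-2s}U_s\tilde f^0+e^{-s}(\nabla+y)\cdot U_s\tilde f^1\big).
\]
Define the kernel
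\[
G(s,s')=e^{(\tau-\cN)(s-s')}\big(\bone_{\cN>\tau}\bone_{s'<s}-\bone_{\cN<\tau}\bone_{s<s'}\big).
\]
Let $\cK$ be the Hilbert space with norm $\|\varphi\|_\cK=\|(1+\cN/\tau)^{\beta/2}\varphi\|$. By Proposition \ref{prop:hermite} (i),
\begin{equation}\label{eq:K}
\|\varphi\|\leq\|\varphi\|_\cK,\qquad\|\varphi\|_{H^\beta}\lesssim\tau^{\beta/2}\|\varphi\|_\cK.
\end{equation}
For $S\in J$, write $\|\cdot\|_S$ for the norm of $L^2([\inf J,S];\cK)$. Consider the $L^2(J;\cK)$-valued local martingale
\[
M_S=\sum_n\int_{\inf J}^S\chi(s')e^{\tau s'}G(\cdot,s')U_{s'}(\tilde gD^\gamma e^n)\,dW^n_{t(s')},
\]
which is well defined by \eqref{eq:qv2} below.

Apply variation of constants to each Hermite coefficient of $v$, using \eqref{eq:selfsim}. If $|k|>\tau$, integrate forward from $\inf J$, where $v$ vanishes. If $|k|<\tau$, integrate backward from $S$. Almost surely, for all $S\in J$ and almost all $s\in[\inf J,S]$, this gives
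\begin{equation}\label{eq:rep2}
v_s=e^{(\tau-\cN)(s-S)}\bone_{\cN<\tau}v_S+\int_{\inf J}^SG(s,s')R_{s'}\,ds'+M_S(s).
\end{equation}
For fixed $S$, the last term is identified by the stochastic Fubini theorem. The identity extends to all $S$ because, for each Hermite coefficient, all terms are continuous in $S$.

\emph{Step 2: the first two terms.} For an eigenvalue $p\in\N_0$ of $\cN$, we have $|p-\tau|\geq\frac12$ and $1+p/\tau\leq6|p-\tau|$. Hence
\[
\frac{(1+p/\tau)^{\beta/2}}{|p-\tau|}\leq6,\qquad\frac{(1+p/\tau)^{\beta/2}\sqrt{p+d}}{|p-\tau|}\lesssim\sqrt\tau.
\]
On the corresponding eigenspace, $G$ is a convolution with a function of $L^1$ norm $|p-\tau|^{-1}$ and squared $L^2$ norm $(2|p-\tau|)^{-1}$. In particular, the first term of \eqref{eq:rep2} has $\|\cdot\|_S$ norm at most $2\|v_S\|$.

On $\cA$ we have $|x-x_0|\geq\varrho$, so for $s\in J$,
\[
\|U_s\bone_\cA\|^2\leq\int_{|y|\geq\varrho e^s/2}e^{-|y|^2}\,dy\lesssim e^{-\varrho^2e^{2s}/8}\leq e^{-4c_1r^{-2}}.
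\]
By \eqref{eq:weight}, it follows that $e^{\tau s}\|U_s\bone_\cA\|\lesssim\cE_j$ on $J$. We now use Proposition \ref{prop:hermite} (ii), \eqref{eq:cutoff2}, and the bounds $e^{-s}\lesssim r$ and $r\sqrt\tau\leq\sqrt{c_2}$. Under the $L$-bounds they yield
\begin{equation}\label{eq:det}
\begin{split}
\|v\|_S&\leq2\|v_S\|+\frac{12}\ell\|e^{\tau s}V\|_{L^2(J';L^2)}\\
&\quad+K(r^2+\sqrt{c_2})\big(\|v\|_{L^2([\inf J,S];L^2)}+\cE_j\big)+\|M_S\|_{L^2(J;\cK)}.
\end{split}
\end{equation}
The right-hand side is finite, hence so is $\|v\|_S$.

\emph{Step 3: the martingale.} Let $\rho=2e^{-s}$ and $\Phi=(U_s\tilde g)h_k$. The pairing $(U_s(\tilde gD^\gamma e^n),h_k)$ equals $D^\gamma e^n$ tested against $\rho^{-d}\Phi((\cdot-x_0)/\rho)$. This function is supported in $B(x_*,3\varrho)$. For such functions, the $H^\gamma(\T^d)$ norm is at most $K$ times the $H^\gamma(\R^d)$ norm. For either choice of $X$, Parseval's identity and \eqref{eq:scaling} thus give
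\[
\sum_n|(U_s(\tilde gD^\gamma e^n),h_k)|^2\leq K\int\scal{\eta}^{2\gamma}|\hat\Phi(\rho\eta)|^2\,d\eta\leq K\rho^{-\alpha}\int\mathsf m(\eta)|\hat\Phi(\eta)|^2\,d\eta.
\]
Since $dt=2e^{-2s}\,ds$, Lemma \ref{lem:hermite} implies
\begin{equation}\label{eq:qv2}
\scal{M}_S\leq Kr^{2-\alpha}\log(2+\tau)\int_{\inf J}^S\chi(s)^2e^{2\tau s}\|U_s\tilde g\|_{H^\beta}^2\,ds.
\end{equation}

Under the $L$-bounds we have
\[
\|U_s\tilde g\|_{H^\beta}\leq K\|V_s\|_{H^\beta},\qquad\|V_s\|_{H^\beta}\leq K.
\]
For $\beta=0$ this follows from \eqref{eq:cutoff2} and $|\tilde w|\leq L$. For $\beta>0$, extend $\Sigma$ from the interval $B(x_*,3\varrho)$ to $\R$ by constants. Then $U_s\tilde g=\Sigma(x_0+\rho\,\cdot)V_s$ and $V_s=\tilde w(x_0+\rho\,\cdot)e^{-y^2/2}$, and both multipliers have $C^\nu$ norm at most $K$.

Recall that $\tau\leq r^{-2}$ and $2-\alpha-2\beta=8\delta$. For large $j$, the bounds \eqref{eq:K} and \eqref{eq:weight} therefore turn \eqref{eq:qv2} into
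\[
\scal{M}_S\leq r^{4\delta}\|v\|_S^2,\qquad\scal{M}_S\leq\cE_j^2e^{4c_1r^{-2}}.
\]
Apply Lemma \ref{lem:mart} with $\kappa=r^{-2\delta}$, $y_0=\cE_j^2/\kappa$ and $y_1=\cE_j^2e^{4c_1r^{-2}}$. Outside an event of probability at most $Kr^{-2}\exp(-r^{-2\delta}/4)$, the $L$-bounds imply
\[
\|M_S\|_{L^2(J;\cK)}\leq\cE_j+r^\delta\|v\|_S\qquad\text{for all }S\in J.
\]
Insert this in \eqref{eq:det}. Choose $c_2$ so small that $K(r^2+\sqrt{c_2})+r^\delta\leq\frac12$ for large $j$. We arrive at
\begin{equation}\label{eq:fixed}
\|v\|_S\leq4\|v_S\|+\frac{24}\ell\|e^{\tau s}V\|_{L^2(J';L^2)}+3\cE_j\qquad\text{for all }S\in J.
\end{equation}

\emph{Step 4: all centres.} Let $\cZ_j\subset\cZ$ be an $r^5$-net with at most $Kr^{-5(d+1)}$ points. There are at most $r^{-2}$ admissible values of $\tau$. The exceptional probabilities are thus summable over $j$, $\tau$ and the points of $\cZ_j$. By the Borel--Cantelli lemma, almost surely the $L$-bounds imply \eqref{eq:fixed} for all large $j$, all admissible $\tau$, and all centres in $\cZ_j$.

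Let $z\in\cZ$ be arbitrary and let $z'\in\cZ_j$ be within distance $r^5$ of it. A given time $t$ has a coordinate $s$ with respect to $z$ and a coordinate $s'$ with respect to $z'$. If either of them lies in $J$, then $t_0-t$ is comparable to $r^2$, and so
\[
|s-s'|\leq Kr^3,\qquad|ds'/ds-1|\leq Kr^3.
\]
On the support of $\tilde w$, the logarithms of the weights in \eqref{eq:norm} for $z$ and for $z'$ differ by at most $K(\tau r^3+r^5r^{-4})\leq Kr$. For large $j$, the weighted norms for the two centres, taken at the same time or over the same set of times, therefore agree up to a factor $2$.

Let $S\in I_{j+1}$ and let $S'\in J$ be the corresponding coordinate for $z'$. The increasing map $s\mapsto s'$ sends $I_j$ into $[j\ell-1,S']$, where $\chi=1$. Its inverse sends $J'$ into $I_{j-1}$. Hence \eqref{eq:fixed} for $z'$ and $S'$ gives, for the centre $z$,
\[
\Psi_j\leq2\Big(8e^{\tau S}\|V_S\|+\frac{48}\ell\Psi_{j-1}+3\cE_j\Big).
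\]
Since $96/\ell\leq\frac14$, this implies \eqref{eq:three}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SUC}]
Take countably many balls as above such that the smaller balls $B(x_*,\varrho)$ cover $O$. We work on the event of full probability on which Proposition \ref{prop:three} holds for each of these balls and each $L$. The rest of the proof is deterministic.

Fix a ball and an $L$ for which the $L$-bounds hold, and set $c_3=\min(\varrho,2e^{-\ell}\sqrt{c_2})$. We claim the following.
\begin{quote}
If $(t_1,x_1)$ is an interior point of $\cZ$ and $w_{t_1}$ does not vanish identically on $B(x_1,c_3)$, then \eqref{eq:finite} holds in a neighbourhood of $(t_1,x_1)$, with uniform $N$ and $\rho_0$.
\end{quote}

By continuity, there are $c>0$ and a ball $B'$ with closure in $B(x_1,c_3)$ such that $|\tilde w|\geq c$ on $B'$ at all times near $t_1$. Let $(t,x)$ range over a small neighbourhood of $(t_1,x_1)$, so that in particular $B'\subset B(x,c_3)$. Let $j_0\geq j_1$ be large and set $r=e^{-j_0\ell}$. Pick $\tau\in\N_0+\frac12$ with $\frac12c_2r^{-2}\leq\tau\leq c_2r^{-2}$. We use the centre $z=(t+\eps,x)\in\cZ$, where $0<\eps\leq e^{-2\ell}r^2$. The choice of $j_0$ and $\tau$ will not depend on $t$, $x$ or $\eps$.

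For $s\in I_{j_0}$, the time $t(s)$ lies in $[t-r^2,t]$, and $c_3^2e^{2s}/4\leq2\tau$. So for $j_0$ large,
\[
\|V_s\|^2\geq(2e^{-s})^{-d}c^2|B'|e^{-2\tau}\geq e^{-2\tau}.
\]
Integrating over the last unit interval of $I_{j_0}$ gives $\Psi_{j_0}\geq e^{\tau(j_0\ell+1)}$. On the other hand, $\|V_s\|\leq K$ gives $\Psi_{j_0-1}\leq Ke^{\tau j_0\ell}$. For $j\geq j_0$ we have $\tau(j-j_0)\ell\leq c_2e^{2j\ell}\leq c_1e^{2j\ell}$, and hence $\cE_j\leq e^{\tau j_0\ell}$. If $j_0$ is large enough, we therefore have
\[
\Psi_{j_0}\geq\Psi_{j_0-1},\qquad\Psi_{j_0}\geq32,\qquad\Psi_{j_0}\geq24\cE_j\quad\text{for all }j\geq j_0.
\]

Suppose that $j\geq j_0$ satisfies $\Psi_j\geq\max(\Psi_{j-1},\Psi_{j_0})$. Then \eqref{eq:three} shows that
\[
e^{\tau S}\|V_S\|\geq\tfrac1{32}\Psi_j\qquad\text{for all }S\in I_{j+1}.
\]
Since $\sqrt\ell=32$, integration over $I_{j+1}$ gives $\Psi_{j+1}\geq\Psi_j$. By induction, $e^{\tau S}\|V_S\|\geq1$ for all $S\geq(j_0+1)\ell$.

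Now take $S=-\frac12\log\eps$, for which $t(S)=t$. By \eqref{eq:norm},
\[
\int|\tilde w_t(x')|^2e^{-|x'-x|^2/(4\eps)}\,dx'\geq\eps^{\tau+d/2}.
\]
Choose $\eps=\rho^3$ with $\rho$ small. The complement of $B(x,\rho)$ contributes at most $Ke^{-1/(4\rho)}$ to the integral. This yields \eqref{eq:finite} with $N=3\tau+2d$, and the claim is proved.

To conclude, fix $t_1>0$ with $w_{t_1}\not\equiv0$. Let $O_0$ be the interior of the zero set of $w_{t_1}$. We show that $O_0$ is relatively closed in $O$. Let $x\in O$ be a limit of points $x_n\in O_0$. Choose a ball and $L$ such that the $L$-bounds hold and $(t_1,x)$ is interior to $\cZ$. Since \eqref{eq:finite} fails at $(t_1,x_n)$, the claim shows that $w_{t_1}=0$ on $B(x_n,c_3)$ for all large $n$. These balls eventually contain $x$, so $x\in O_0$.

As $O$ is connected and $w_{t_1}\not\equiv0$, the set $O_0$ is empty. The hypothesis of the claim therefore holds at every $x_1\in O$, for a suitable ball and $L$. This proves the theorem.
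\end{proof}

\subsection{Nonlinear equations}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The difference $w=u-\bar u$ satisfies \eqref{eq:linear} on $X$, with $F=f^0+\Div f^1$ and
\[
f^0=b(u)-b(\bar u),\qquad f^1=a(u)-a(\bar u),\qquad g=\sigma(u)-\sigma(\bar u).
\]
In all three cases \eqref{eq:pointwise} holds on compact sets, because $u$ and $\bar u$ are continuous. We check the remaining assumptions of Theorems \ref{thm:BU} and \ref{thm:SUC}.

In case (i) we have $\beta=0$, and \eqref{eq:ineq} follows directly from \eqref{eq:pointwise}.

In case (ii), the constant in \eqref{eq:pointwise} is global. Let $\psi(x)=e^{-(c_0+1)\scal{x}}$. The process $\psi w$ is continuous in $L^2(\R^d)$ and satisfies \eqref{eq:linear} with the coefficients \eqref{eq:cutoff}. Since $|\nabla\psi|+|\Delta\psi|$ is bounded by a multiple of $\psi$, it satisfies \eqref{eq:ineq}. We apply Theorem \ref{thm:BU} to $\psi w$.

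In case (iii), write $g=\Sigma w$ with $\Sigma=\int_0^1\sigma'(\bar u+qw)\,dq$, and write $f^1$ in the same way. These multipliers are bounded in $C^{\vartheta\nu}$, locally uniformly in time, and $\vartheta\nu>\gamma=\beta$. Hence
\[
\|g\|_{H^\beta}+\|f^1\|_{H^\beta}+\|f^0\|\leq L\|w\|_{H^\beta}
\]
on bounded time intervals, which gives \eqref{eq:ineq}. The paths of $w$ are continuous in $L^2$ and locally bounded in $C^\nu\subset H^\beta$. The additional assumption of Theorem \ref{thm:SUC} holds with the exponent $\vartheta\nu$.

Theorem \ref{thm:BU} now gives (a). By (a), Theorem \ref{thm:SUC} with $O=X$ applies at every point of $(0,\infty)\times X$. Covering $\mathcal C$ by finitely many of the resulting neighbourhoods gives (b) for small $\rho$. The remaining $\rho\in(0,1]$ are handled by monotonicity of the integral, after decreasing $c$.
\end{proof}

\end{document}
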